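\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\mathrm{gr}}
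\newcommand{\mult}{\mathrm{e}}
\newcommand{\la}{\lambda}
\numberwithin{equation}{section}

\begin{document}

\title[Convexity of Hilbert series of filtrations]{Convexity of Hilbert series of filtrations and canonical degenerations of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert series of a filtration of a local ring is log convex along geodesics, with an explicit modulus of convexity. We deduce that the normalized volume minimizer of a klt singularity is the endpoint of a canonical continuous path of valuations. Each valuation on the path is the unique minimizer of a functional built from the log discrepancy and the full Hilbert series. It is quasi-monomial, has finitely generated graded ring, and degenerates the singularity to a klt cone. The minimum values interpolate between the local volume and the log canonical threshold of the maximal ideal. They are lower semicontinuous in families, and each of them detects smoothness.
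\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{center}
\emph{In this article, $x\in (X,\Delta)$ is a complex klt singularity of dimension $n\geq 1$,\\ $\Delta$ is a $\bQ$-divisor, and $(R,\fm)$ is the local ring at the closed point $x$.}
\end{center}

\medskip

The local theory of K-stability attaches a canonical degeneration to $x\in(X,\Delta)$. It comes from the valuation that minimizes Li's normalized volume \cite{Li18}. This valuation exists, is quasi-monomial, is unique up to scaling, and has finitely generated graded ring \cite{Blu18,Xu20,XZ21,XZ25}. Blum, Liu, and Qi \cite{BLQ24} explained the uniqueness by showing that the multiplicity of a filtration is convex along geodesics.

The multiplicity records only the leading term of the colengths of a filtration $\fa_\bullet$. It does not see any individual ideal $\fa_\la$, and it does not distinguish a filtration from its saturation. We replace it with the \emph{Hilbert series}
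\[
Z(\fa_\bullet)\coloneqq \sum_{\la\geq 0}\dim (\fa_\la/\fa_{>\la})\,e^{-\la},
\]
which sees every colength, and develop the minimization theory for this invariant. For a valuation $v$ we write $Z(v)\coloneqq Z(\fa_\bullet(v))$. The volume is recovered as $\vol(v)=\lim_{s\to0}s^nZ(sv)$.

\subsection{Hilbert series and geodesics}
Recall from \cite{BLQ24} that the geodesic joining two $\fm$-filtrations $\fa_{\bullet,0}$ and $\fa_{\bullet,1}$ is
\[
\fa_{\la,t}\coloneqq\sum_{\la=(1-t)\mu+t\nu}\fa_{\mu,0}\cap\fa_{\nu,1}.
\]
We compare two filtrations by the uniform distance between the associated seminorms,
\[
d(\fa_\bullet,\fb_\bullet)\coloneqq\sup_{f\in R}\left|e^{-\ord_{\fa}(f)/2}-e^{-\ord_{\fb}(f)/2}\right|,
\qquad \ord_\fa(f)\coloneqq\sup\{\la\mid f\in\fa_\la\}.
\]

\begin{theorem}\label{t:convex}
Let $\fa_{\bullet,0}$ and $\fa_{\bullet,1}$ be linearly bounded $\fm$-filtrations, and set $Z_t\coloneqq Z(\fa_{\bullet,t})$. Then $\log Z_t$ is convex on $[0,1]$, and
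\[
\tfrac12\log Z_0+\tfrac12\log Z_1-\log Z_{1/2}\ \geq\ \frac{d(\fa_{\bullet,0},\fa_{\bullet,1})^2}{8\min\{Z_0,Z_1\}}.
\]
In particular, $\log Z_t$ is affine only if $\fa_{\bullet,0}=\fa_{\bullet,1}$.
\end{theorem}

The estimate controls all $f\in R$ simultaneously, and its constant does not depend on $R$. It will imply that the minimizing sequences below are Cauchy.

\subsection{Canonical degenerations}
For $T\in\bR_{>0}$, define the \emph{free energy} of a valuation $v\in\Val_{X,x}$, and of the singularity, by
\[
F_T(v)\coloneqq A_{X,\Delta}(v)+T\log Z(v)
\quad\text{and}\quad
F_T(x,X,\Delta)\coloneqq\inf_{v\in\Val_{X,x}}F_T(v).
\]
Unlike the normalized volume, $F_T$ is not invariant under scaling. The following is our main result.

\begin{theorem}\label{t:main}
For every $T>0$, the following statements hold.
\begin{enumerate}
\item There is a unique $v_T\in\Val_{X,x}$ that minimizes $F_T$.
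\item There is a constant $c(n,T)>0$, depending only on $n$ and $T$, such that
\[
F_T(v)-F_T(v_T)\geq c(n,T)\, d(v,v_T)^2\quad\text{for all }v\in\Val_{X,x}.
\]
\item The valuation $v_T$ is quasi-monomial and $\gr_{v_T}R$ is finitely generated. The induced degeneration $(\Spec\gr_{v_T}R,\Delta_{v_T})$ of $(X,\Delta)$ is klt.
\item The map $T\mapsto v_T$ is continuous with respect to $d$.
\end{enumerate}
\end{theorem}

The constant in (2) is uniform over all klt singularities of dimension $n$. It requires no bound on the local volume, the multiplicity, or the index. The two ends of the path $(v_T)_{T>0}$ recover familiar invariants.

\begin{theorem}\label{t:limits}
Let $v_*$ be the minimizer of the normalized volume with $A_{X,\Delta}(v_*)=1$.
\begin{enumerate}
\item As $T\to0$, we have $v_T(f)/(nT)\to v_*(f)$ for every nonzero $f\in R$, and
\[
F_T(x,X,\Delta)=nT\big(1-\log(nT)\big)+T\log\nvol(x,X,\Delta)+o(T).
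\]
\item As $T\to\infty$, we have $A_{X,\Delta}(v_T)/v_T(\fm)\to\lct(\fm)$, and
\[
F_T(x,X,\Delta)=\lct(\fm)\log T+O(1).
\]
\end{enumerate}
\end{theorem}

\subsection{Comparison and semicontinuity}
Liu and Xu proved that $\nvol(x,X)\leq n^n$, with equality only at smooth points \cite[Appendix A]{LX19}. Blum and Liu proved that the local volume is lower semicontinuous \cite{BL21}. Both phenomena hold for the full Hilbert series.

\begin{theorem}\label{t:smooth}
For every $T>0$,
\[
F_T(x,X,\Delta)\leq n\big((1+T)\log(1+T)-T\log T\big).
\]
Equality holds for one, and then for every, $T$ if and only if $X$ is smooth at $x$ and $x\notin\operatorname{Supp}\Delta$.
\end{theorem}

\begin{theorem}\label{t:lsc}
Let $(\mathcal X,\mathcal D)\to B$ be a $\bQ$-Gorenstein flat family of klt singularities over a normal variety, with section $\sigma$. For every $T>0$, the function $b\mapsto F_T(\sigma(b),\mathcal X_b,\mathcal D_b)$ on closed points is lower semicontinuous in the Zariski topology.
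\end{theorem}

\begin{remark}[Relation to earlier work]
The geodesics, the joint distribution of the jumping numbers of two filtrations, and the strategy for uniqueness come from \cite{BLQ24}, which builds on \cite{XZ21,BLXZ23}. For a grading of a cone, $Z$ is the index character of \cite{MSY08,CS18}. The new ingredients are the modulus of convexity in Theorem \ref{t:convex} and the variational inequality in Proposition \ref{p:variation}. The first replaces the generic limits of \cite{Blu18} in the proof of existence. The second verifies the finite generation criterion of Xu and Zhuang \cite{XZ25}, which we use as a black box together with \cite{Xu20}.

Our results extend the variational theory but not the boundedness theory. We do not prove discreteness or an ascending chain condition for $F_T$, and we obtain no new case of the ACC for minimal log discrepancies or of termination of flips.
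\end{remark}

\medskip

Section \ref{s:prelim} collects the results that we quote. Section \ref{s:geodesics} proves Theorem \ref{t:convex}, and Section \ref{s:min} proves Theorem \ref{t:main}. Theorems \ref{t:limits}, \ref{t:smooth}, and \ref{t:lsc} are deduced in Section \ref{s:app}. Section \ref{s:global} compares our constructions with global ones.

\section{Preliminaries}\label{s:prelim}

\subsection{Filtrations}
As in \cite{BLQ24}, an \emph{$\fm$-filtration} is a decreasing, left continuous family $\fa_\bullet=(\fa_\la)_{\la>0}$ of $\fm$-primary ideals with $\fa_\la\fa_\mu\subset\fa_{\la+\mu}$. We put $\fa_\la=R$ for $\la\leq0$. It is \emph{linearly bounded} if $\fa_\la\subset\fm^{\lceil c\la\rceil}$ for some $c>0$ and all $\la>0$. For $\la\geq0$, we write $\fa_{>\la}\coloneqq\bigcup_{\mu>\la}\fa_\mu$ and $\gr^\la_\fa R\coloneqq\fa_\la/\fa_{>\la}$.

The colength $\ell(R/\fa_\la)=\sum_{\mu<\la}\dim\gr^\mu_\fa R$ grows at most polynomially, since $\fa_1^{\lceil\la\rceil}\subset\fa_\la$. Therefore
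\begin{equation}\label{e:laplace}
Z(\fa_\bullet)=\int_0^\infty\ell(R/\fa_\la)\,e^{-\la}\,d\la\ \in[1,\infty).
\end{equation}
In particular, $\fa_\bullet\subset\fb_\bullet$ implies $Z(\fb_\bullet)\leq Z(\fa_\bullet)$.

\subsection{Valuations}
Let $\Val_{X,x}$ be the set of real valuations of $\bC(X)$ centered at $x$. We identify $v$ with the filtration $\fa_\la(v)\coloneqq\{f\in R\mid v(f)\geq\la\}$, and write $w\geq v$ if $w(f)\geq v(f)$ for all $f\in R$. Every multiple of $v(\fm)$ is a value of $v$ on $R$, so
\begin{equation}\label{e:Zvm}
Z(v)\geq\sum_{j\geq0}e^{-jv(\fm)}\geq 1/v(\fm).
\end{equation}

We abbreviate $A\coloneqq A_{X,\Delta}$. This function is positive, homogeneous, and lower semicontinuous for pointwise convergence \cite{JM12,BdFFU15}. By the Izumi inequality \cite[Theorem 3.1]{Li18}, there is $C_0>0$ such that
\begin{equation}\label{e:izumi}
v(f)\leq C_0\,A(v)\,\ord_\fm(f)\qquad\text{for all }f\in R\text{ and all }v\text{ with }A(v)<\infty.
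\end{equation}

The volume of $v$ is $\vol(v)=\lim_{\la\to\infty} n!\,\ell(R/\fa_\la(v))/\la^n$. The local volume $\nvol(x,X,\Delta)$ is the minimum of $A(v)^n\vol(v)$ over valuations with $A(v)<\infty$. Dominated convergence in \eqref{e:laplace} gives
\begin{equation}\label{e:Zvol}
\lim_{s\to0}s^nZ(sv)=\vol(v).
\end{equation}

\subsection{Log canonical thresholds}
All thresholds are taken with respect to $(X,\Delta)$ unless stated otherwise. By \cite{JM12,Blu18}, an $\fm$-filtration satisfies
\begin{equation}\label{e:lct}
\lct(\fa_\bullet)\coloneqq\lim_{m\to\infty}m\cdot\lct(\fa_m)=\inf\{A(v)\mid v\in\Val_{X,x},\ \fa_\bullet\subset\fa_\bullet(v)\}.
\end{equation}
If this number is finite, then $\fa_\bullet$ is linearly bounded by \eqref{e:izumi}. We will also use the standard bound $\lct(\fm)\leq n$.

\begin{proposition}[{\cite[Proposition 5.1]{BLQ24}, \cite[Theorem 3.11]{XZ21}}]\label{p:lctconvex}
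Along a geodesic,
\[
\lct(\fa_{\bullet,t})\leq(1-t)\lct(\fa_{\bullet,0})+t\,\lct(\fa_{\bullet,1}).
\]
\end{proposition}

A \emph{$\bQ$-complement} of $x\in(X,\Delta)$ is an effective $\bQ$-Cartier $\bQ$-divisor $\Gamma$ such that $(X,\Delta+\Gamma)$ is lc near $x$.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{Xu20}; see also \cite[Section 3]{XZ25}}]\label{t:xu}
If $\lct(\fa_\bullet)<\infty$, then the infimum in \eqref{e:lct} is attained by a quasi-monomial valuation that is an lc place of $(X,\Delta+\Gamma)$ for some $\bQ$-complement $\Gamma$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.1]{XZ25}}]\label{t:xz}
Assume $X$ is affine. Let $\pi\colon(Y,E)\to X$ be a projective log smooth model of $(X,\Delta)$, and let $v\in\Val_{X,x}$ be monomial on $(Y,E)$. Suppose $v$ is an lc place of $(X,\Delta+\Gamma)$ for a $\bQ$-complement $\Gamma$. Suppose also that $\pi_*^{-1}\Gamma\geq G$, where $G$ is an effective ample $\bQ$-divisor containing no stratum of $E$. Then $\gr_vR$ is finitely generated and $(\Spec\gr_vR,\Delta_v)$ is klt.
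\end{theorem}

Finally, we need two facts from \cite{BL21}. Here $\mult(\fa)$ denotes the Hilbert--Samuel multiplicity.

\begin{proposition}[\cite{BL21}]\label{p:bl}\leavevmode
\begin{enumerate}
\item In a $\bQ$-Gorenstein flat family of klt singularities over a normal base, let $\fa$ be an ideal sheaf cosupported on the section. Then $b\mapsto\lct(\mathcal X_b,\mathcal D_b;\fa_b)$ is lower semicontinuous.
\item For $\delta,\epsilon\in(0,1)$, there is $k_0$ such that $n!\,\ell(R/\fa)\geq(1-\epsilon)\mult(\fa)$ whenever $k\geq k_0$ and $\fm^k\subset\fa\subset\fm^{\lceil\delta k\rceil}$.
\end{enumerate}
\end{proposition}

\section{Hilbert series and geodesics}\label{s:geodesics}

Fix two linearly bounded $\fm$-filtrations $\fa_\bullet=\fa_{\bullet,0}$ and $\fb_\bullet=\fa_{\bullet,1}$. The klt assumption is not used in this section.

\subsection{The joint spectrum}
\begin{definition}
The \emph{joint spectrum} of $(\fa_\bullet,\fb_\bullet)$ is the list $(x_i,y_i)_{i\geq0}$ in which each $(\la,\mu)\in\bR_{\geq0}^2$ occurs
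\[
h(\la,\mu)\coloneqq\dim\frac{\fa_\la\cap\fb_\mu}{\fa_{>\la}\cap\fb_\mu+\fa_\la\cap\fb_{>\mu}}
\]
times. Since $h(0,0)\geq1$, we may arrange that $(x_0,y_0)=(0,0)$.
\end{definition}

The images of the $\fa_\la\cap\fb_\mu$ form a filtration of the finite-dimensional space $\gr^\la_\fa R$. It vanishes for $\mu\gg0$ by linear boundedness, and its graded pieces have dimension $h(\la,\mu)$. Hence
\begin{equation}\label{e:count}
\dim\operatorname{im}\big(\fa_\la\cap\fb_\mu\to\gr^\la_\fa R\big)=\#\{i\mid x_i=\la,\ y_i\geq\mu\}.
\end{equation}
In particular,
\begin{equation}\label{e:witness}
\text{for each nonzero $f\in R$, there is $i$ with $x_i=\ord_\fa(f)$ and $y_i\geq\ord_\fb(f)$.}
\end{equation}
The same statements hold with the two filtrations exchanged.

The next lemma is a form of the colength formula in \cite[Section 4.2]{BLQ24}.

\begin{lemma}\label{l:Zt}
For $t\in[0,1]$, we have $Z_t=\sum_ie^{-(1-t)x_i-ty_i}$.
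\end{lemma}

\begin{proof}
The cases $t=0,1$ follow from \eqref{e:count}. Fix $t\in(0,1)$ and $\la>0$, and choose $N$ with $\fm^N\subset\fa_{\la/(1-t)}\cap\fb_{\la/t}$. Only the terms with $\mu,\nu\geq0$ are needed in the sum defining $\fa_{\la,t}$, and all ideals in those terms contain $\fm^N$.

Choose a basis of $R/\fm^N$ compatible with both induced filtrations. Then $\fa_{\la,t}/\fm^N$ is spanned by the basis vectors whose weights $(\mu,\nu)$ satisfy $(1-t)\mu+t\nu\geq\la$. Each remaining weight $(\mu,\nu)$ occurs $h(\mu,\nu)$ times, because the ideals in the definition of $h(\mu,\nu)$ contain $\fm^N$. Thus
\[
\ell(R/\fa_{\la,t})=\#\{i\mid(1-t)x_i+ty_i<\la\},
\]
and \eqref{e:laplace} gives the formula.
\end{proof}

We obtain two probability vectors and their Hellinger distance $H=H(\fa_\bullet,\fb_\bullet)$:
\[
p_i\coloneqq\frac{e^{-x_i}}{Z_0},\qquad q_i\coloneqq\frac{e^{-y_i}}{Z_1},\qquad H^2\coloneqq\frac12\sum_i\big(\sqrt{p_i}-\sqrt{q_i}\big)^2.
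\]
We write $P(\,\cdot\,)$ for the sum of the $p_i$ over the indices satisfying a given condition.

\begin{lemma}\label{l:shift}
Suppose $\fa_\bullet=\fa_\bullet(v)$ for a valuation $v$. Let $f\in R$ be nonzero, and set $\alpha=v(f)$ and $\beta=\ord_\fb(f)$. For all $\tau,r\in\bR$,
\[
P(y_i-\tau x_i\geq r+\beta-\tau\alpha)\ \geq\ e^{-\alpha}\,P(y_i-\tau x_i\geq r).
\]
\end{lemma}

\begin{proof}
Multiplication by $f$ gives an injection $\gr_v^\la R\to\gr_v^{\la+\alpha}R$. It sends the image of $\fa_\la\cap\fb_\mu$ into the image of $\fa_{\la+\alpha}\cap\fb_{\mu+\beta}$. Take $\mu=\tau\la+r$, apply \eqref{e:count}, multiply by $e^{-\la-\alpha}/Z_0$, and sum over $\la$.
\end{proof}

\subsection{Proof of Theorem \ref{t:convex}}

\begin{proposition}\label{p:hellinger}
We have
\[
\tfrac12\log Z_0+\tfrac12\log Z_1-\log Z_{1/2}\ \geq\ H^2\ \geq\ \frac{d(\fa_\bullet,\fb_\bullet)^2}{8\min\{Z_0,Z_1\}}.
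\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:Zt}, $Z_{1/2}/\sqrt{Z_0Z_1}=\sum_i\sqrt{p_iq_i}=1-H^2$. This gives the first inequality.

For the second, we may assume $Z_0\leq Z_1$. Each $i$ satisfies $|\sqrt{p_i}-\sqrt{q_i}|\leq\sqrt2H$. For $i=0$, this reads $|Z_0^{-1/2}-Z_1^{-1/2}|\leq\sqrt2H$. Therefore
\[
Z_0^{-1/2}\big|e^{-x_i/2}-e^{-y_i/2}\big|\leq\big|\sqrt{p_i}-\sqrt{q_i}\big|+e^{-y_i/2}\big|Z_1^{-1/2}-Z_0^{-1/2}\big|\leq2\sqrt2H
\]
for all $i$. Now let $f\in R$ be nonzero. If $\ord_\fa(f)\leq\ord_\fb(f)$, the index given by \eqref{e:witness} satisfies
\[
0\leq e^{-\ord_\fa(f)/2}-e^{-\ord_\fb(f)/2}\leq e^{-x_i/2}-e^{-y_i/2}.
\]
Otherwise, we use \eqref{e:witness} with the filtrations exchanged. Hence $d(\fa_\bullet,\fb_\bullet)\leq\sqrt{8Z_0}\,H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:convex}]
Convexity follows from Lemma \ref{l:Zt} and H\"older's inequality. The estimate is Proposition \ref{p:hellinger}. A filtration is determined by its order function, which gives the last assertion.
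\end{proof}

\section{Minimizers of the free energy}\label{s:min}

Fix $T>0$ and write $F_T\coloneqq F_T(x,X,\Delta)$. For an $\fm$-filtration, set
\[
D_T(\fa_\bullet)\coloneqq\lct(\fa_\bullet)+T\log Z(\fa_\bullet).
\]
By \eqref{e:lct}, $D_T(\fa_\bullet(v))\leq F_T(v)$. Conversely, $\fa_\bullet\subset\fa_\bullet(v)$ implies $Z(v)\leq Z(\fa_\bullet)$, so \eqref{e:lct} also gives $F_T\leq D_T(\fa_\bullet)$. Thus
\begin{equation}\label{e:infD}
F_T=\inf_{\fa_\bullet}D_T(\fa_\bullet).
\end{equation}

\subsection{An upper bound}
Set $g(T)\coloneqq(1+T)\log(1+T)-T\log T$. This is the minimum of $s-T\log(1-e^{-s})$ over $s>0$, attained at $s=\log(1+T)$.

\begin{lemma}\label{l:upper}
There is a decreasing graded sequence $(\fb_m)_{m\geq1}$ of $\fm$-primary ideals with $\ell(R/\fb_m)=\binom{m+n-1}{n}$ and $\lct(\fb_m)\leq n/m$. For $s=\log(1+T)$, the filtration $\fa_\la\coloneqq\fb_{\lceil\la/s\rceil}$ satisfies
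\[
F_T\leq D_T(\fa_\bullet)\leq n\,g(T).
\]
\end{lemma}

\begin{proof}
Choose a smooth pointed curve $(C,0)$ and a morphism $\gamma\colon C\to X$ with $\gamma(0)=x$, sending $C\setminus\{0\}$ into $X_{\rm reg}\setminus\operatorname{Supp}\Delta$. Let $\fb_m$ be the flat limit of the ideals $\fm_{\gamma(c)}^m$ as $c\to0$. Flat limits preserve colengths and the inclusions required of a decreasing graded sequence. Proposition \ref{p:bl}(1), applied to $X\times C\to C$, gives $\lct(\fb_m)\leq n/m$. Hence $\lct(\fa_\bullet)\leq ns$ and $Z(\fa_\bullet)=(1-e^{-s})^{-n}$.
\end{proof}

\subsection{Existence and uniqueness}
Let $\fa_\bullet$ and $\fb_\bullet$ have finite thresholds. Apply \eqref{e:infD} to the midpoint of the geodesic between them. Propositions \ref{p:lctconvex} and \ref{p:hellinger} give
\begin{equation}\label{e:key}
\frac{T\,d(\fa_\bullet,\fb_\bullet)^2}{8\min\{Z(\fa_\bullet),Z(\fb_\bullet)\}}\ \leq\ T\,H(\fa_\bullet,\fb_\bullet)^2\ \leq\ \frac{D_T(\fa_\bullet)+D_T(\fb_\bullet)}2-F_T.
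\end{equation}

\begin{proposition}\label{p:exist}
There is a unique valuation $v_T$ with $F_T(v_T)=F_T$. It is quasi-monomial, and $\lct(\fa_\bullet(v_T))=A(v_T)$. Moreover, $\fa_\bullet(v_T)$ is the only $\fm$-filtration that minimizes $D_T$.
\end{proposition}

\begin{proof}
Choose valuations $v_j$ with $F_T(v_j)\to F_T$. Both terms of $F_T(v_j)$ are non-negative, so we may assume that $A(v_j)$ and $Z(v_j)$ are bounded. By \eqref{e:key}, the sequence is Cauchy for $d$. Hence the functions $e^{-v_j/2}$ converge uniformly on $R$.

Put $v(f)\coloneqq\lim_jv_j(f)$. This is finite for $f\neq0$ by \eqref{e:izumi}, and it is positive on $\fm$ by \eqref{e:Zvm}. The valuation axioms pass to the limit, so $v\in\Val_{X,x}$. Lower semicontinuity gives $A(v)\leq\liminf_j A(v_j)$.

Fix $\la,\epsilon>0$. Uniform convergence gives $\fa_{\la+\epsilon}(v_j)\subset\fa_\la(v)$ for $j\gg0$. By Fatou's lemma and \eqref{e:laplace},
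\[
Z(v)\leq\liminf_j\int_0^\infty\ell(R/\fa_{\la+\epsilon}(v_j))\,e^{-\la}\,d\la\leq e^\epsilon\liminf_jZ(v_j).
\]
Letting $\epsilon\to0$ shows that $v_T\coloneqq v$ is a minimizer.

By \eqref{e:infD}, $\fa_\bullet(v_T)$ minimizes $D_T$ and has threshold $A(v_T)$. Both uniqueness statements follow from \eqref{e:key}. Finally, Theorem \ref{t:xu} gives a quasi-monomial valuation $w\geq v_T$ with $A(w)=A(v_T)$. Since $Z(w)\leq Z(v_T)$, uniqueness forces $w=v_T$.
\end{proof}

\subsection{A variational inequality}
Let $v$ and $w$ be valuations of finite log discrepancy. Using the joint spectrum of $(v,w)$, set
\[
S(v;w)\coloneqq\sum_ip_iy_i.
\]
Note that $S(v;v)=\sum_ip_ix_i$, and that this sum is finite.

\begin{proposition}\label{p:variation}
A valuation $v$ with $A(v)<\infty$ equals $v_T$ if and only if
\[
A(v)=T\,S(v;v)\quad\text{and}\quad A(w)\geq T\,S(v;w)\ \text{ for all $w$ with $A(w)<\infty$.}
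\]
\end{proposition}

\begin{proof}
Suppose $v=v_T$. Along the geodesic from $v$ to $w$, Proposition \ref{p:lctconvex} and \eqref{e:infD} give
\[
(1-t)A(v)+tA(w)+T\log Z_t\geq A(v)+T\log Z_0.
\]
By Lemma \ref{l:Zt} and the inequality $\log u\leq u-1$,
\[
A(w)-A(v)\geq T\sum_ip_i\,\frac{1-e^{-t(y_i-x_i)}}t.
\]
The summands are absolutely summable at $t=1$, and they increase as $t$ decreases to $0$. Monotone convergence yields
\begin{equation}\label{e:firstvar}
A(w)-A(v)\geq T\sum_ip_i(y_i-x_i).
\end{equation}
For $w=cv$, we have $y_i=cx_i$. Taking both $c>1$ and $c<1$ shows that $A(v)=T\,S(v;v)$. Now \eqref{e:firstvar} gives $A(w)\geq T\,S(v;w)$.

Conversely, the two conditions imply \eqref{e:firstvar}. Jensen's inequality gives
\[
\log Z(w)-\log Z(v)\geq-\sum_ip_i(y_i-x_i),
\]
and hence $F_T(w)\geq F_T(v)$.
\end{proof}

\begin{lemma}\label{l:vm}
We have $v_T(\fm)\geq\log\big(1+T/\lct(\fm)\big)\geq\log(1+T/n)$.
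\end{lemma}

\begin{proof}
Choose $f\in\fm$ with $v_T(f)=v_T(\fm)\eqqcolon\mu$, and let $w$ satisfy $A(w)<\infty$. Lemma \ref{l:shift} for $f^j$, with $\tau=r=0$, gives $P(y_i\geq jw(\fm))\geq e^{-j\mu}$. Therefore
\[
A(w)\geq T\,S(v_T;w)\geq T\,w(\fm)\sum_{j\geq1}P(y_i\geq jw(\fm))\geq\frac{T\,w(\fm)}{e^\mu-1}.
\]
Taking the infimum of $A(w)/w(\fm)$ proves the lemma.
\end{proof}

\subsection{Finite generation}
Each element of $R$ contributes to \eqref{e:firstvar} with positive weight. This lets us perturb the boundary in an arbitrary direction.

\begin{proposition}\label{p:perturb}
Let $f\in R$ be nonzero. For all sufficiently small rational $\epsilon>0$, the valuation $v_T$ is an lc place of a $\bQ$-complement $\Gamma$ of $x\in(X,\Delta)$ with $\Gamma\geq\epsilon\operatorname{div}(f)$.
\end{proposition}

\begin{proof}
Write $v=v_T$ and $\epsilon_0\coloneqq Te^{-v(f)}/Z(v)$. Let $w\geq v$ be a valuation with $w\neq v$ and $A(w)<\infty$. Since $Z(w)\leq Z(v)$, uniqueness of the minimizer gives $A(w)>A(v)$.

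By \eqref{e:count}, the joint spectrum of $(v,w)$ satisfies $y_i\geq x_i$ for all $i$. We may therefore keep in \eqref{e:firstvar} only the index given by \eqref{e:witness}. This gives
\[
A(w)-A(v)\geq\epsilon_0\big(w(f)-v(f)\big).
\]
Choose a rational $\epsilon\in(0,\epsilon_0)$ such that $(X,\Delta')$ is klt near $x$, where $\Delta'\coloneqq\Delta+\epsilon\operatorname{div}(f)$. Then
\[
A_{X,\Delta'}(w)-A_{X,\Delta'}(v)\geq(1-\epsilon/\epsilon_0)\big(A(w)-A(v)\big)>0.
\]
Thus $v$ is the only valuation that attains the infimum \eqref{e:lct} for $\fa_\bullet(v)$ on $(X,\Delta')$. By Theorem \ref{t:xu}, it is an lc place of a $\bQ$-complement $\Gamma'$ of $(X,\Delta')$. Take $\Gamma\coloneqq\Gamma'+\epsilon\operatorname{div}(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}[Proof of Theorem \ref{t:main}]
Statement (1) is part of Proposition \ref{p:exist}. Lemma \ref{l:upper} gives $Z(v_T)\leq e^{ng(T)/T}$. Hence \eqref{e:key} proves (2) with
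\[
c(n,T)=\tfrac14\,T\,e^{-ng(T)/T}.
\]

For (3), we may assume $X$ is affine. By Proposition \ref{p:exist}, $v_T$ is monomial on a projective log smooth model $\pi\colon(Y,E)\to X$. Let $G$ be a general very ample divisor on $Y$, and choose a nonzero regular function $f$ vanishing on $\pi(G)$. The complement in Proposition \ref{p:perturb} satisfies $\pi_*^{-1}\Gamma\geq\epsilon G$, so Theorem \ref{t:xz} applies.

For (4), the minimality of $v_{T'}$ gives
\[
F_T(v_{T'})-F_T(v_T)\leq(T-T')\big(\log Z(v_{T'})-\log Z(v_T)\big).
\]
The right side tends to $0$ as $T'\to T$, by the above bound on $Z$. Now apply (2).
\end{proof}

\begin{example}
Let $x$ be the torus fixed point of a $\bQ$-Gorenstein affine toric variety $X=\Spec\bC[\sigma^\vee\cap M]$. Let $\psi\in M_\bQ$ equal $1$ on the primitive generators of $\sigma$. By uniqueness, $v_T$ is torus invariant, hence monomial. Thus
\[
F_T(x,X)=\min_{\xi\in\operatorname{Int}\sigma}\Big(\langle\psi,\xi\rangle+T\log\sum_{m\in\sigma^\vee\cap M}e^{-\langle m,\xi\rangle}\Big).
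\]
\end{example}

\section{Applications}\label{s:app}

\subsection{The endpoints of the path}

\begin{proof}[Proof of Theorem \ref{t:limits}]
(1) Write $s\coloneqq A(v_T)$, $w_T\coloneqq v_T/s$, $\rho\coloneqq s/(nT)$, and $V\coloneqq\nvol(x,X,\Delta)$. Then
\begin{equation}\label{e:rescale}
F_T/T+n\log(nT)-n=n(\rho-1-\log\rho)+\log\big(s^nZ(v_T)\big).
\end{equation}
Comparing with $nTv_*$ and using \eqref{e:Zvol}, we see that the upper limit of the left side as $T\to0$ is at most $\log V$.

By \eqref{e:izumi} and the bound $\ell(R/\fm^k)\geq k^n/n!$, we have $s^nZ(v_T)\geq C_0^{-n}$. So \eqref{e:rescale} shows that $\rho$ stays bounded away from $0$ and $\infty$. By Lemma \ref{l:vm}, there is $c>0$ with $w_T(\fm)\geq c$ for small $T$. It follows that
\[
\fm^{\lceil\mu/c\rceil}\subset\fa_\mu(w_T)\subset\fm^{\lceil\mu/C_0\rceil}\quad\text{for all }\mu>0.
\]
We also have $\mult(\fa_\mu(w_T))\geq\mu^n\vol(w_T)\geq\mu^nV$. Given $\epsilon>0$, Proposition \ref{p:bl}(2) provides $\mu_0$, independent of $T$, such that
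\[
s^nZ(v_T)=\int_0^\infty s^n\ell\big(R/\fa_{\la/s}(w_T)\big)e^{-\la}\,d\la\geq(1-\epsilon)V\int_{s\mu_0}^\infty\frac{\la^n}{n!}e^{-\la}\,d\la.
\]
Thus $\liminf s^nZ(v_T)\geq V$. Since $\rho-1-\log\rho\geq0$, we conclude from \eqref{e:rescale} that $\rho\to1$ and $s^nZ(v_T)\to V$. This proves the expansion of $F_T$.

It remains to show that $w_T(f)\to v_*(f)$. The valuations $sv_*$ and $v_T$ have the same log discrepancy, and $Z(sv_*)/Z(v_T)\to1$. By \eqref{e:key},
\[
H(sv_*,v_T)^2\leq\tfrac12\log\big(Z(sv_*)/Z(v_T)\big)\to0.
\]
For the joint spectrum of $(sv_*,v_T)$, we have
\[
2H^2=\sum_ip_i\big(1-\sqrt{q_i/p_i}\big)^2\quad\text{and}\quad\frac{q_i}{p_i}=\frac{Z(sv_*)}{Z(v_T)}\,e^{x_i-y_i}.
\]
Therefore $P(|y_i-x_i|\geq\eta)\to0$ for each $\eta>0$.

Suppose that $w_T(f)\geq v_*(f)+2\eta$ along a sequence $T\to0$. Apply Lemma \ref{l:shift} to $f^{\lceil1/s\rceil}$, with $\tau=1$ and $r=-\eta$. Here $\alpha$ is bounded and $\beta-\alpha\geq2\eta$, so
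\[
P(y_i-x_i\geq\eta)\geq e^{-\alpha}P(y_i-x_i\geq-\eta).
\]
The left side tends to $0$ and the right side does not, which is a contradiction. The numbers $w_T(f)$ are bounded by \eqref{e:izumi}. So the same argument with the two valuations exchanged rules out $v_*(f)\geq w_T(f)+2\eta$.

(2) For $T\geq2$, the filtration $\fa_\la=\fm^{\lceil\la/\log T\rceil}$ has threshold $\lct(\fm)\log T$, and
\[
Z(\fa_\bullet)=\sum_{k\geq0}\dim(\fm^k/\fm^{k+1})\,T^{-k}=1+O(1/T).
\]
Together with Lemma \ref{l:vm} and \eqref{e:infD}, this gives
\[
\lct(\fm)\log(1+T/n)\leq\lct(\fm)\,v_T(\fm)\leq A(v_T)\leq F_T\leq\lct(\fm)\log T+O(1).
\]
Both assertions follow.
\end{proof}

\subsection{Characterization of smooth points}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
The inequality is Lemma \ref{l:upper}.

Suppose $x$ is a smooth point outside $\operatorname{Supp}\Delta$. Colengths and thresholds of $\fm$-primary ideals are unchanged by passing to \'etale coordinates. By \eqref{e:infD}, we may therefore assume that $x$ is the origin of $\mathbb A^n$. Uniqueness shows that $v_T$ is $\mathrm{GL}_n$-invariant. Its valuation ideals are then homogeneous. The forms of a given degree are an irreducible representation, so $v_T$ is constant on the nonzero ones. Hence $v_T=s\cdot\ord_\fm$ for some $s$, and $F_T=n\,g(T)$.

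Conversely, suppose $F_T=n\,g(T)$ for some $T$, and put $s=\log(1+T)$. The filtration in Lemma \ref{l:upper} then minimizes $D_T$ and has threshold $ns$. By Proposition \ref{p:exist}, it equals $\fa_\bullet(v_T)$. Thus $v_T/s$ is quasi-monomial with value group $\mathbb Z$, so it equals $\ord_E$ for a prime divisor $E$ on a log resolution $Y$ of $(X,\Delta)$. Moreover,
\[
A(\ord_E)=n\quad\text{and}\quad\dim\gr^m_{\ord_E}R=\binom{m+n-1}{n-1}.
\]

Choose a general point $z\in E$ and local coordinates $u_1,\dots,u_n$ at $z$ with $E=\{u_1=0\}$. The map $f\mapsto(f/u_1^m)|_E$ identifies $\gr^m_{\ord_E}R$ with a subspace $W_m\subset\mathcal O_{E,z}$. Set
\[
J_m\coloneqq\sum_{j\geq1}\dim\big(W_m\cap\fm_{E,z}^j\big).
\]
Let $J_m^0$ be the same number for the space of polynomials of degree at most $m$ in $u_2,\dots,u_n$. That space has the same dimension as $W_m$, and it meets each $\fm_{E,z}^j$ in the least possible dimension. Hence $J_m\geq J_m^0$. If equality holds for $m=1$, then $W_1\cap\fm_{E,z}^2=0$.

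For $t>0$, let $w_t$ be the monomial valuation at $z$ with weights $(s,st,\dots,st)$. Then $w_t\geq v_T$ and $A(w_t)-A(v_T)=(n-1)st$. If $\ord_E(f)=m$ and the image of $f$ in $W_m$ vanishes to order $j$ at $z$, then
\[
w_t(f)-v_T(f)\geq s\min\{jt,1\}.
\]
All terms of \eqref{e:firstvar} for $w=w_t$ are non-negative. Divide that inequality by $st$, keep the terms with $m$ at most a fixed bound, and let $t\to0$. Removing the bound gives the first inequality in
\[
n-1\ \geq\ \frac T{Z(v_T)}\sum_{m\geq0}e^{-sm}J_m\ \geq\ \frac T{Z(v_T)}\sum_{m\geq0}e^{-sm}J_m^0\ =\ \frac{T(n-1)}{e^s-1}\ =\ n-1.
\]
The first equality uses $Z(v_T)=(1-e^{-s})^{-n}$ and
\[
\sum_{m\geq0}e^{-sm}J_m^0=\sum_{k\in\mathbb Z_{\geq0}^n}(k_2+\dots+k_n)\,e^{-s(k_1+\dots+k_n)}.
\]

We conclude that $J_1=J_1^0$, so $W_1\to\mathcal O_{E,z}/\fm_{E,z}^2$ is an isomorphism. Ratios of elements of $W_1$ therefore give local coordinates on $E$. It follows that a basis of $\gr^1_{\ord_E}R$ is algebraically independent in $\gr_{\ord_E}R$. Comparing Hilbert functions shows that these $n$ elements generate $\gr_{\ord_E}R$. Their lifts generate $\fm$ modulo $\fa_m(\ord_E)$ for every $m$, and hence modulo $\fm^2$ by \eqref{e:izumi}. So $R$ is regular and $\ord_E=\ord_\fm$. Finally, $n=A(\ord_\fm)=n-\operatorname{mult}_x\Delta$, which gives $x\notin\operatorname{Supp}\Delta$.
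\end{proof}

\subsection{Semicontinuity}
The exponential weight in \eqref{e:laplace} lets us truncate filtrations uniformly in a family.

\begin{proof}[Proof of Theorem \ref{t:lsc}]
Write $(R_b,\fm_b)$ for the local ring of $\mathcal X_b$ at $\sigma(b)$, and $F_T(b)$ for its free energy. The embedding dimensions are bounded, so there is $r$ with $\ell(R_b/\fm_b^k)\leq k^r$ for all $b$ and all $k\geq1$. Put $\mu\coloneqq\log(1+T/n)$. Fix an integer $M\geq1$, and set $N\coloneqq M^2$ and $K\coloneqq\lceil M/\mu\rceil$.

A \emph{chain} over $b$ is a sequence of ideals $\fm_b\supset\fb_1\supset\dots\supset\fb_N\supset\fm_b^K$. It generates the filtration
\[
\fg_\la\coloneqq\sum_{j_1+\dots+j_k\geq M\la}\fb_{j_1}\cdots\fb_{j_k}.
\]
A valuation $v$ satisfies $\fg_\bullet\subset\fa_\bullet(v)$ exactly when $v(\fb_j)\geq j/M$ for all $j$. Hence
\begin{equation}\label{e:chain}
\lct(\fg_\bullet)=\frac{N!}M\,\lct\Big(\sum_{j=1}^N\fb_j^{N!/j}\Big).
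\end{equation}
We have $\fg_\la\supset\fb_{\lceil M\la\rceil}$ for $\la\leq M$, and $\fg_\la\supset\fm_b^{K\lceil\la/M\rceil}$ for $\la>M$. Therefore
\[
Z(\fg_\bullet)\leq Z'\coloneqq\int_0^M\ell\big(R_b/\fb_{\lceil M\la\rceil}\big)e^{-\la}\,d\la+\tau_M,
\qquad
\tau_M\coloneqq\int_M^\infty\big(2\la(1+\mu^{-1})\big)^re^{-\la}\,d\la.
\]
Let $G_M(b)$ be the infimum of $\lct(\fg_\bullet)+T\log Z'$ over all chains over $b$. By \eqref{e:infD}, $F_T(b)\leq G_M(b)$.

Let $v$ be the minimizer over $b$. By Lemma \ref{l:vm}, the ideals $\fb_j=\fa_{j/M}(v)$ form a chain. For this chain, $\fg_\bullet\subset\fa_\bullet(v)$ and $Z'\leq(e^{1/M}+\tau_M)Z(v)$. Thus
\[
F_T(b)\leq G_M(b)\leq F_T(b)+T\log\big(e^{1/M}+\tau_M\big).
\]
So $G_M\to F_T$ uniformly on $B$, and it suffices to show that each $G_M$ is lower semicontinuous.

The $K$-th power of the ideal of $\sigma(B)$ defines a finite $B$-scheme. Chains are parametrized by a closed subscheme of a product of its relative Hilbert schemes, and this subscheme is projective over $B$. Let $Q\to B$ be the normalization of its reduction. The function $Z'$ depends only on colengths, so it is locally constant on $Q$. By \eqref{e:chain} and Proposition \ref{p:bl}(1), $\lct(\fg_\bullet)$ is lower semicontinuous on $Q$.

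The sublevel sets of $\lct(\fg_\bullet)+T\log Z'$ are therefore closed. By Noetherianity, the infimum on each fiber of $Q\to B$ is attained. Hence every sublevel set of $G_M$ is the image of a closed set under a proper morphism, and is closed.
\end{proof}

\section{Relation to global results}\label{s:global}

For a log Fano pair, the $\delta$-invariant is approximated by the invariants $\delta_m$ of Fujita and Odaka \cite{FO18}. These are defined by basis type divisors in a single degree. Proposition \ref{p:variation} is a local inequality of the same kind. It uses all degrees at once, with a basis element of order $\la$ receiving the weight $Te^{-\la}/Z(v_T)$. Its asymptotic counterpart is the notion of a K-semistable valuation in \cite{XZ21}.

The functional $D_T$ is the sum of a log canonical threshold and the logarithm of a Laplace transform. In this respect it resembles the non-Archimedean $H$-functional, whose minimizer gives the optimal degeneration of a Fano variety \cite{DS20,HL24,BLXZ23}. The convexity of that functional also rests on H\"older's inequality. There the Laplace transform is taken of a limit measure, in which a single section has no mass. Here the measure is discrete and every atom has positive mass, which is the source of the pointwise estimates in Propositions \ref{p:hellinger} and \ref{p:perturb}.

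\begin{thebibliography}{BdFFU15}

\bibitem[Blu18]{Blu18} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. \textbf{154} (2018).

\bibitem[BL21]{BL21} H. Blum and Y. Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[BLQ24]{BLQ24} H. Blum, Y. Liu, and L. Qi, \emph{Convexity of multiplicities of filtrations on local rings}, Compos. Math. \textbf{160} (2024).

\bibitem[BLXZ23]{BLXZ23} H. Blum, Y. Liu, C. Xu, and Z. Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi \textbf{11} (2023).

\bibitem[BdFFU15]{BdFFU15} S. Boucksom, T. de Fernex, C. Favre, and S. Urbinati, \emph{Valuation spaces and multiplier ideals on singular varieties}, Recent advances in algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{417} (2015).

\bibitem[CS18]{CS18} T. Collins and G. Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. \textbf{109} (2018).

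\bibitem[DS20]{DS20} R. Dervan and G. Sz\'ekelyhidi, \emph{The K\"ahler--Ricci flow and optimal degenerations}, J. Differential Geom. \textbf{116} (2020).

\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[HL24]{HL24} J. Han and C. Li, \emph{Algebraic uniqueness of K\"ahler--Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. \textbf{28} (2024).

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Li18]{Li18} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

\bibitem[LX19]{LX19} Y. Liu and C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019).

\bibitem[MSY08]{MSY08} D. Martelli, J. Sparks, and S.-T. Yau, \emph{Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. \textbf{280} (2008).

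\bibitem[Xu20]{Xu20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. \textbf{38} (2025).

\end{thebibliography}

\end{document}
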